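# Almost everywhere asymptotics for Siegel measures

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

This paper has two purposes. The first is to show that in dimension at least three the almost everywhere form of Veech's theorem on Siegel measures needs no additional hypothesis. The second is to show that in the plane it does need one, and to find the optimal moment condition.

We begin with notation and the earlier results. Let $N\ge2$, $G=\mathrm{SL}(N,\mathbf R)$ and $K=\mathrm{SO}(N)$. Let $m$ be Lebesgue measure and $B$ the open unit ball. Denote by $\mathcal R_N$ the space of locally finite Borel measures on $\mathbf R^N$ with no atom at $0$, in the $C_c(\mathbf R^N)$ topology. The group $G$ acts by $(g\nu)(\psi)=\nu(\psi\circ g)$. Put
$$
N_\nu(R)=\nu(RB),\qquad M(\nu)=\sup_{R>0}\frac{N_\nu(R)}{R^N},\qquad \nu_t(\psi)=e^{-Nt}\int\psi(e^{-t}x)\,\nu(dx).
$$
A *Siegel measure* is a $G$-invariant ergodic probability measure $\mu$ on $\mathcal R_N$ such that $M(\nu)<\infty$ a.e.

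THEOREM 0.1 (Veech [16, Theorems 0.12 and 14.11]). *For each Siegel measure $\mu$ there is $c(\mu)<\infty$ such that*
$$
\int\nu(\psi)\,\mu(d\nu)=c(\mu)\int\psi\,dm\qquad(\psi\ge0\text{ Borel}).\tag{0.2}
$$
*One has $N_\nu(R)/R^N\to c(\mu)m(B)$ in $L^1(\mu)$. If a.e. $\nu$ is even, then $\nu_t(\psi)\to c(\mu)\int\psi\,dm$ in $L^1(\mu)$ for $\psi\in C_c(\mathbf R^N)$. The convergence holds a.e. provided that $\nu(B)\in L^2(\mu)$ and, when $N=2$, that a spectral gap assumption is satisfied.*

Later pointwise results also assume more than a first moment. Working on strata of translation surfaces, Eskin and Masur [6] obtained a.e. convergence from an $L^{1+\epsilon}$ hypothesis and no spectral gap, by means of an ergodic theorem of Nevo [10]. For strata, square integrability is proved in [1], and a power saving in [11]. The weakest hypothesis in the relevant ergodic theorems known to us is $L\log L$, in the theorem of Bowen and Nevo [3] on ball and sector averages in rank one.

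Call a $G$-invariant ergodic probability measure $\mu$ on $\mathcal R_N$ *integrable* if $\nu(B)\in L^1(\mu)$. For such $\mu$, (0.2) follows from uniqueness of the invariant measure on $\mathbf R^N\setminus\{0\}$. Every Siegel measure is integrable by Theorem 0.1. Our main theorem is

THEOREM 0.3. *Let $\mu$ be integrable, and let $c=c(\mu)$.*

I. *For every Borel $\psi\in L^1(\mathbf R^N)$, $\nu_t(\psi)\to c\int\psi\,dm$ in $L^1(\mu)$.*

II. *If $N\ge3$, then*
$$
\lim_{t\to\infty}\nu_t=cm\qquad(\mu\text{-a.e. }\nu),\tag{0.4}
$$
*and $\mu\{M(\nu)>\lambda\}\le C_Nc/\lambda$ for all $\lambda>0$. The same holds if $N=2$ and $\mu$ has a spectral gap, with a constant which depends on the gap.*

III. *If $N=2$, then (0.4) holds whenever*
$$
\int\nu(B)\log\log\big(e^e+\nu(B)\big)\,\mu(d\nu)<\infty.\tag{0.5}
$$

IV. *If $N=2$ and $\mu$ is any Siegel measure, there is $c^*\in[c,\infty)$ such that, for a.e. $\nu$, the set of limit points of $\nu_t$ as $t\to\infty$ is $\{am\mid c\le a\le c^*\}$.*

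In particular, when $N\ge3$ the integrable measures are exactly the Siegel measures, and all of them satisfy (0.4). When $N=2$ the inequality $c^*>c$ can occur, and (0.5) cannot be weakened, even for point processes.

THEOREM 0.6. *Let $\varphi\ge1$ be nondecreasing on $[0,\infty)$, with $\varphi(r)=o(\log\log r)$. There is a Siegel measure $\mu$ on $\mathcal R_2$ with $\int\nu(B)\varphi(\nu(B))\,\mu(d\nu)<\infty$ such that a.e. $\nu$ is counting measure on a discrete set $\Pi=-\Pi$ and satisfies*
$$
0<\liminf_{R\to\infty}\frac{N_\nu(R)}{R^2}<\limsup_{R\to\infty}\frac{N_\nu(R)}{R^2}<\infty .
$$

Part III comes from an ergodic theorem which, for balls in $\mathrm{SL}(2,\mathbf R)$, replaces the class $L\log L$ of [3] by the optimal one. Let $\beta_t$ be normalized Haar measure on $\{g\mid\|g\|\le e^t\}$, where $\|\cdot\|$ is operator norm, and write $\beta_tf(x)=\int f(gx)\beta_t(dg)$.

THEOREM 0.7. *Let $\mathrm{SL}(2,\mathbf R)$ act ergodically on a standard probability space $(X,\mu)$, preserving $\mu$. If $\int|f|\log\log(e^e+|f|)\,d\mu<\infty$, then $\beta_tf\to\int f\,d\mu$ a.e. For every $\varphi$ as in Theorem 0.6 there are such an action and $f\ge0$ with $\int f\varphi(f)\,d\mu<\infty$ for which $\beta_tf$ diverges a.e.*

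Part I of Theorem 0.3 is proved in Section 1. Section 2 contains an energy estimate which uses only the first moment, and Part II is deduced from it in Section 3. Sections 4–5 prove the convergence assertion of Theorem 0.7, and Section 6 gives Parts III–IV. The counterexample occupies Sections 7–9.

Several of the ideas have antecedents. The convexity argument in Section 2 is of a kind familiar for martingale square functions (cf. [4]). Section 5 adapts the filling scheme of Chacon and Ornstein [5]. A related device, partial balayage, gives a logarithmic bound for the heat maximal operator in Spector and Stockdale [14], a bound improved in [17]. The use of time delays to defeat an $L^1$ ergodic theorem is due to Ornstein [12], and Tao [15] carried it over to free groups. Our delays are generated differently, in order to reach the threshold (0.5) and to keep $M(\nu)$ finite.

The results concern general Siegel measures. They do not address the conjecture that *every* translation surface has quadratic asymptotics.

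Constants $C$ may change from line to line. Unless something else is indicated, they depend at most on $N$.

## 1. Mean convergence

In Sections 1–3, $\mu$ is integrable and $\mathbf E$ denotes its integral. We may assume $c=c(\mu)>0$. By (0.2), $\mathbf E\,\nu_t(\psi)=c\int\psi\,dm$ for all $t$.

Write $x=(x_1,x')$, with $x'=(x_2,\dots,x_N)$. Let $b(x')\ge0$ be Borel, zero where $x_N=0$, with $\int|x_N|b\,dx'<\infty$. For a bounded interval $I=[\alpha,\alpha')$ put
$$
\psi_{I,b}(x)=|I|^{-1}\,1_I(x_1/x_N)\,b(x').
$$
The integral of $\psi_{I,b}$ does not depend on $I$.

LEMMA 1.1. *The distribution of $\nu_t(\psi_{I,b})$ is that of $\nu(\psi_{[0,L),b})$, where $L=|I|e^{Nt}$.*

*Proof.* The map $gx=(e^{(N-1)t}(x_1-\alpha x_N),\,e^{-t}x')$ belongs to $G$, and $\psi_{[0,L),b}(gx)=e^{-Nt}\psi_{I,b}(e^{-t}x)$. □

*Proof of Theorem* 0.3, I. Let $gx=(x_1-x_N,x')$ and $f(\nu)=\nu(\psi_{[0,1),b})$. Up to an error $O(1/L)$ in $L^1(\mu)$,
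$$
\nu(\psi_{[0,L),b})=L^{-1}\sum_{0\le j<\lfloor L\rfloor}f(g^j\nu).
$$
By Moore's theorem [9], every closed noncompact subgroup of $G$ is ergodic for $\mu$. The mean ergodic theorem for $g$ and Lemma 1.1 therefore give the assertion for $\psi_{I,b}$. These functions span a dense subspace of $L^1(\mathbf R^N)$, as one sees in the coordinates $(x_1/x_N,x')$. Since $\mathbf E|\nu_t(\psi)|\le c\|\psi\|_1$, the general case follows. □

## 2. An energy estimate

Let $w(x)$ be the multiple of $(1+|x|^2)^{-N}$ with integral $1$, and set
$$
u(\nu,t)=\nu_t(w).
$$
Then $\mathbf Eu(\cdot,t)=c$ and $M(\nu)\le C\sup_tu(\nu,t)$. The ratio $w\circ g/w$ is bounded above and below, locally uniformly in $g\in\mathrm{GL}(N,\mathbf R)$. Thus $\{u(\nu,0)<\infty\}$ is an invariant set of full measure, to which we restrict attention. On it we may differentiate under the integral, and we find
$$
|\partial_tu|\le3Nu,\qquad \frac d{ds}u(e^{sY}\nu,t)\Big|_{s=0}=\nu_t\big(\operatorname{div}(w\,Yx)\big)\quad(\operatorname{tr}Y=0).\tag{2.1}
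$$
For $\lambda>0$ and a real Borel function $\phi=O(w)$, define a seminorm by
$$
[\phi]_\lambda^2=\int_{\mathbf R}\mathbf E\big(\nu_t(\phi)^2\,1_{\{u(\nu,t)\le\lambda\}}\big)\,dt.
$$
It is invariant under $K$. It is countably subadditive on series such that $\sum|\phi_j|=O(w)$.

LEMMA 2.2. *Let $I_-,I_+$ be the halves of $I$, and let $h_I=1_{I_-}-1_{I_+}$. If $\phi(x)=b(x')h_I(x_1/x_N)$, with $b$ real and zero where $x_N=0$, and if $|\phi|\le Aw$, then*
$$
[\phi]_\lambda^2\le CA\lambda c\int|\phi|\,dm.
$$

*Proof.* We may assume $b\ge0$. Put $z_\pm=|I|\,\nu_t(\psi_{I_\pm,b})$ and $z=|I|\,\nu_t(\psi_{I,b})$. Then
$$
z=\tfrac12(z_-+z_+),\qquad\nu_t(\phi)=\tfrac12(z_--z_+).
$$
Where $u\le\lambda$ we have $z_\pm\le\Lambda:=2A\lambda$. Let $\Phi(r)=r^2$ for $0\le r\le\Lambda$ and $\Phi(r)=2\Lambda r-\Lambda^2$ for $r\ge\Lambda$. Since $\Phi$ is convex,
$$
\nu_t(\phi)^2\,1_{\{u\le\lambda\}}\le\tfrac12\Phi(z_-)+\tfrac12\Phi(z_+)-\Phi(z).
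$$
Let $F(t)=\mathbf E\Phi(z)$ and $\tau=(\log2)/N$. By Lemma 1.1 the right side has expectation $F(t-\tau)-F(t)$. Its integral over any interval of $t$ is at most $\tau\sup F$. Finally, $0\le F\le2\Lambda c\int|\phi|\,dm$. □

Lemmas 1.1 and 2.2 hold with any two distinct coordinates in place of $x_1,x_N$. By varying the coordinates we obtain an estimate with no preferred direction.

THEOREM 2.3. *Let $V$ be a $C^2$ vector field on $\mathbf R^N\setminus\{0\}$ such that $|x|^{k-1}|D^kV|\le w$ for $k=0,1,2$. Then*
$$
[\operatorname{div}V]_\lambda^2\le C\lambda c\qquad(\lambda>0).
$$

*Proof.* Use a finite smooth partition of unity, homogeneous of degree zero, and the $K$-invariance of the seminorm. At the cost of a constant we may assume that $V$ is supported in the open cone $\{0<x_i<2x_j\text{ for all }i,j\}$. The terms $\partial_iV_i$ are all treated alike, so we consider $\phi=\partial_1V_1$.

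Fix $x'$ with $x_N>0$. The function $s\mapsto\phi(sx_N,x')$ is supported in $(0,2)$, has integral zero, and has Lipschitz constant at most $Cw(0,x')$. Its Haar expansion over the dyadic subintervals of $[0,2)$ converges everywhere and has no constant term:
$$
\phi(x)=\sum_Ib_I(x')h_I(x_1/x_N),\qquad|b_I(x')|\le C|I|\,w(0,x')\,1_{\{x_N>0\}}.
$$
For $0\le x_1\le2x_N$ we have $w(0,x')\le Cw(x)$. Also $\int|x_N|w(0,x')\,dx'<\infty$. The term indexed by $I$ is therefore bounded by $C|I|w$ and has $L^1$ norm at most $C|I|^2$. By Lemma 2.2 its seminorm is at most $C|I|^{3/2}(\lambda c)^{1/2}$. Since $\sum_I|I|^{3/2}<\infty$, the theorem follows. □

Call $\nu$ *bounded* if $\limsup_{R\to\infty}N_\nu(R)/R^N<\infty$. In that case $\nu_t(rB)\le C_\nu\max(r,e^{-t})^N$ for all $r>0$. Hence $\{\nu_t\mid t\ge0\}$ is relatively compact, and its limit points have no atom at $0$. Moreover $u(\nu,t)$ is bounded for $t\ge0$, and if $t_k\to\infty$ and $\nu_{t_k}\to\eta$, then $u(\nu,t_k)\to\eta(w)$.

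COROLLARY 2.4. *For a.e. bounded $\nu$, every limit point of $\nu_t$ as $t\to\infty$ is a multiple of $m$.*

*Proof.* Let $\phi\in C_c^\infty(\mathbf R^N\setminus\{0\})$ have integral zero. Since $\mathbf R^N\setminus\{0\}$ is connected, $\phi$ is the divergence of a smooth field with compact support in that set. Apply Theorem 2.3 for every integer $\lambda$. It follows that $\int_0^\infty\nu_t(\phi)^2dt<\infty$ for a.e. bounded $\nu$. The derivative of $\nu_t(\phi)$ is $O(u)$, hence bounded, and so $\nu_t(\phi)\to0$.

Now take $\phi=\psi-(\int\psi\,dm)\psi_0$, where $\int\psi_0\,dm=1$ and $\psi$ runs through a countable family in $C_c^\infty(\mathbf R^N\setminus\{0\})$ which determines measures. Every limit point $\eta$ satisfies $\eta=\eta(\psi_0)m$. □

## 3. Actions with a spectral gap

We say that $\mu$ has a *spectral gap* if there are a compact set $\Omega\subseteq G$ and $\epsilon_0>0$ such that
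$$
\max_{g\in\Omega}\|f\circ g-f\|_2\ge\epsilon_0\|f-\mathbf Ef\|_2\qquad(f\in L^2(\mu)).\tag{3.1}
$$
When $N\ge3$, Kazhdan's theorem [8] provides $\Omega$ and $\epsilon_0$ which serve for every ergodic action. In this section we assume (3.1), and constants may depend on $\Omega$ and $\epsilon_0$.

LEMMA 3.2. *Let $\theta:\mathbf R\to[0,1]$ be $C^1$ and constant on $[\lambda,\infty)$. Let $J$ be the set of $t$ such that $\mu\{\theta(u(\cdot,t))>0\}\le1/2$. Then*
$$
\int_J\mu\{\theta(u(\cdot,t))=1\}\,dt\le C\lambda c\,\|\theta'\|_\infty^2.
$$

*Proof.* Put $f_t=\theta(u(\cdot,t))$, and let $\{Y_i\}$ be a basis of the Lie algebra. Every element of $\Omega$ is a product of a bounded number of elements $e^{sY_i}$ with $|s|\le1$. Thus (3.1) implies $\operatorname{Var}f_t\le C\sum_i\|Y_if_t\|_2^2$. By (2.1) and Theorem 2.3,
$$
\int_{\mathbf R}\operatorname{Var}f_t\,dt\le C\|\theta'\|_\infty^2\sum_i[\operatorname{div}(w\,Y_ix)]_\lambda^2\le C\lambda c\,\|\theta'\|_\infty^2.
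$$
For $t\in J$ the Schwarz inequality gives $(\mathbf Ef_t)^2\le\frac12\mathbf Ef_t^2$. Hence $\mu\{f_t=1\}\le2\operatorname{Var}f_t$. □

*Proof of Theorem* 0.3, II. Let $\lambda\ge2c$. Choose $\theta=0$ on $(-\infty,\lambda]$ and $\theta=1$ on $[2\lambda,\infty)$, with $|\theta'|\le2/\lambda$. Then $J=\mathbf R$, so
$$
\int_{\mathbf R}\mu\{u(\cdot,t)\ge2\lambda\}\,dt\le Cc/\lambda.
$$
If $\sup_tu(\nu,t)>4\lambda$, then by (2.1) we have $u\ge2\lambda$ on an interval of length $(\log2)/(3N)$. Hence $\mu\{\sup_tu>4\lambda\}\le Cc/\lambda$. For $\lambda<2c$ this bound is trivial. The inequality for $M(\nu)$ follows, and in particular a.e. $\nu$ is bounded.

Next let $\epsilon>0$. Choose $\theta=0$ on $[c-\epsilon,c+\epsilon]$ and $\theta=1$ outside $(c-2\epsilon,c+2\epsilon)$. By Part I, $J$ contains all large $t$. For a.e. $\nu$, the set $\{t>0\mid|u(\nu,t)-c|\ge2\epsilon\}$ therefore has finite measure. By (2.1), each large $t$ with $|u-c|\ge3\epsilon$ lies in an interval of fixed length contained in this set. Such $t$ consequently form a bounded set. Thus $u(\nu,t)\to c$ a.e., and Corollary 2.4 gives (0.4). □

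## 4. Ball averages

From now on $N=2$. In Sections 4–5, $(X,\mu)$ is as in Theorem 0.7, and a measure $\gamma$ on $G$ acts by $\gamma f(x)=\int f(gx)\gamma(dg)$. Put
$$
a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad v_s=\begin{pmatrix}1&0\\s&1\end{pmatrix},\qquad G_t=\{\|g\|\le e^t\}.
$$
Let $\sigma_t$ be the bi-$K$-invariant probability measure on $Ka_tK$. Bi-$K$-invariant probability measures define commuting self-adjoint operators, and
$$
\beta_t=\frac1{\sinh^2t}\int_0^t\sigma_\tau\sinh2\tau\,d\tau.\tag{4.1}
$$
Since $G_t=G_t^{-1}$ and $G_sG_t\subseteq G_{s+t}$, comparison of densities gives
$$
\beta_t\le C\beta_{t+1}\beta_1,\qquad\beta_t\beta_2\le C\beta_{t+2}\qquad(t\ge1).\tag{4.2}
$$
Set $\beta^*f=\sup_{t\ge1}\beta_t|f|$. The next lemma is the argument of [3], with attention to the constant.

LEMMA 4.3. *If $f$ is bounded, then $\beta_tf\to\int f\,d\mu$ a.e. For $1<p\le2$ one has $\|\beta^*f\|_p\le C(p-1)^{-1}\|f\|_p$. If $0\le h\le1$ and $0<\delta\le1/e$, then*
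$$
\int(\beta^*h-\delta)_+\,d\mu\le C\log(1/\delta)\,\|h\|_1.\tag{4.4}
$$

*Proof.* We have $v_s\in Ka_\tau K$ when $s=2\sinh\tau$. With $r=2\sinh t$, (4.1) becomes
$$
\beta_tf(x)=\int_K\frac2{r^2}\int_0^r(\sigma_0f)(v_skx)\,s\,ds\,dk.
$$
The flow $v_s$ is ergodic by Moore's theorem. Birkhoff's theorem and bounded convergence give the first assertion, and the maximal ergodic theorem for the flow gives the second. For (4.4) take $p=1+1/\log(1/\delta)$, and use $(z-\delta)_+\le\delta^{1-p}z^p=ez^p$ and $\|h\|_p^p\le\|h\|_1$. □

Let $S$ be the probability measure on $G$ with Haar density proportional to $\|g\|^{-3}$. For $f\ge0$,
$$
Sf(gx)\le\|g\|^3Sf(x).\tag{4.5}
$$
Put $Tf=f\circ a_1$, and for integers $n\ge0$ define
$$
A_n=\beta_1T^nS=\sigma_n\beta_1S.
$$
By (4.2) and $\beta_1\le CS$ we have $\beta_tf\le C\beta_{t+1}Sf$. By (4.5) we have $\sigma_\tau Sf\le C\sigma_{\lfloor\tau\rfloor}Sf$ and $Sf\le C\beta_1Sf$. Therefore
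$$
\beta^*f\le C\sup_{n\ge0}A_nf\qquad(f\ge0).\tag{4.6}
$$

LEMMA 4.7. *There are a self-adjoint operator $Z$ on $L^2(\mu)$, with $0\le Z\le1/2$, and operators $P_1,P_2$ of norm at most $C$ such that*
$$
\|\sigma_t-e^{-tZ}P_1\|+\|\beta_t-e^{-tZ}P_2\|\le Ce^{-t/2}\qquad(t\ge1).
$$
*Consequently, for integers $q\ge1$,*
$$
\Big\|\sup_{k\ge q,\ k\in\mathbf Z}|(\beta_k-\beta_{k+1})f|\Big\|_2\le\frac Cq\|f\|_2.\tag{4.8}
$$

*Proof.* The $\sigma_t$ vanish on the orthocomplement of the $K$-invariant vectors. On those vectors, by the classification of spherical unitary representations [7], they are simultaneously equivalent to multiplication by
$$
\omega_z(t)=\frac1{2\pi}\int_0^{2\pi}(e^{2t}\cos^2\theta+e^{-2t}\sin^2\theta)^{-z/2}\,d\theta,\qquad z\in[0,1]\cup(1+i\mathbf R).
$$
For $0\le z\le1/2$, splitting the integral at $|\cos\theta|=e^{-2t}$ gives
$$
\omega_z(t)=e^{-zt}\big(b(z)+O(e^{-t})\big),\qquad b(z)=\frac1{2\pi}\int_0^{2\pi}|\cos\theta|^{-z}d\theta\le C.
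$$
For real $z$, $\omega_z(t)$ is convex in $z$ and equal to $\omega_{2-z}(t)$. Hence the remaining parameters satisfy $|\omega_z(t)|\le\omega_{1/2}(t)\le Ce^{-t/2}$.

Let $Z,P_1,P_2$ be multiplication by $z$, $b(z)$ and $2b(z)/(2-z)$ on the part $z\in[0,1/2]$, and zero elsewhere. This gives the estimate for $\sigma_t$, and (4.1) gives the estimate for $\beta_t$.

It follows that the first and second differences of $k\mapsto\beta_k$ have norms $O(k^{-1})$ and $O(k^{-2})$. The supremum in (4.8) is at most
$$
|(\beta_q-\beta_{q+1})f|+\sum_{k\ge q}|(\beta_k-2\beta_{k+1}+\beta_{k+2})f|,
$$
which proves (4.8). □

For $i\ge0$ let $J_i=[2^i,2^{i+1})\cap\mathbf Z$. A function of height $e^D$ need only be observed at $O(D^2)$ times in each $J_i$.

LEMMA 4.9. *Let $D\ge2$ be an integer. There is a set $\mathcal N$ of nonnegative integers, with at most $8D^2$ elements in each $J_i$, such that whenever $0\le f\le e^D$,*
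$$
\sup_{n\ge0}A_nf\le2\sup_{n\in\mathcal N}A_nf+\mathcal E,\qquad\|\mathcal E\|_2\le C\|f\|_1^{1/2}.
$$

*Proof.* Put $0$ in $\mathcal N$, and all of $J_i$ if $2^i<4D^2$. From each remaining $J_i$ take the progression which starts at $2^i$ and has step $\lfloor2^i/(4D^2)\rfloor$. For a polynomial $p$ of degree at most $D$, Markov's inequality states that $|p'|\le2D^22^{-i}\max|p|$ on $[2^i,2^{i+1}]$. Hence
$$
\max_{J_i}|p|\le2\max_{\mathcal N\cap J_i}|p|.
$$
It is therefore enough to approximate $n\mapsto A_nf(x)$ on each remaining $J_i$ by such a polynomial, in such a way that the supremum of all the errors has $L^2$ norm at most $C\|f\|_1^{1/2}$.

Let $f'=P_1\beta_1Sf$. Replacing $A_nf$ by $e^{-nZ}f'$ for all $n\ge4D^2$ costs at most $Ce^{-2D^2}\|f\|_2$. Put $t_i=3\cdot2^{i-1}$ and $\pi_k(y)=e^{-y}y^k/k!$. Then
$$
e^{-nZ}f'=\sum_{k\ge0}(1-n/t_i)^k\,\pi_k(t_iZ)f',\qquad|1-n/t_i|\le1/3\quad(n\in J_i).
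$$
For $k\ge1$ the function $\pi_k$ is unimodal, is at most $1$, and satisfies $\int_0^\infty\pi_k\,dy/y=1/k$. Thus $\sum_i\pi_k(t_iz)^2\le C$ for all $z\ge0$. The terms with $k>D$ are bounded, for all $i$ and $n$ at once, by
$$
\sum_{k>D}3^{-k}\Big(\sum_i|\pi_k(t_iZ)f'|^2\Big)^{1/2}.
$$
This function has $L^2$ norm at most $C3^{-D}\|f\|_2$. Since $\|f\|_2\le e^{D/2}\|f\|_1^{1/2}$, the lemma follows. □

## 5. A filling scheme

We now dominate the truncated averages of $f$ by averages of bounded functions, released at different times, whose total mass is comparable to that of $f$.

LEMMA 5.1. *Let $f\ge0$ be bounded and Borel, and let $\mathcal N$ be a set of nonnegative integers. There are functions $0\le h_n\le1$, $n\ge0$, with $h_n=0$ for $n\notin\mathcal N$, such that $H=\sum h_n$ satisfies $H\le2$, $\|H\|_1\le C\|f\|_1$, and*
$$
\min(1,A_nf)\le2H+C\sum_{j<n}\beta_{n-j+5}h_j\qquad(n\in\mathcal N).\tag{5.2}
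$$

*Proof.* Let $W\phi(x)=\int(1-|s|)_+\phi(v_sx)\,ds$. Start with $r_0=Sf$. Given $r_n$ and $h_j$ for $j<n$, put $\rho_n=\beta_1r_n$. Define $\eta_n=1/(1+\rho_n)$ if $n\in\mathcal N$ and $\sum_{j<n}h_j\le1$, and $\eta_n=0$ otherwise. Then set
$$
h_n=\eta_n\rho_n,\qquad\chi_n=\tfrac12W\beta_1\eta_n,\qquad r_{n+1}=T\big((1-\chi_n)r_n\big).
$$
By construction $h_n\le1$, $H\le2$, and $\min(1,\rho_n)\le2H$ for $n\in\mathcal N$. Telescoping gives
$$
A_nf=\rho_n+\sum_{j<n}\beta_1T^{n-j}(\chi_jr_j),\qquad\sum_j\|\chi_jr_j\|_1\le\|f\|_1.\tag{5.3}
$$

We claim that $r_n(v_sx)\le e^{3|s|}r_n(x)$. For $n=0$ this follows from (4.5). The function $s\mapsto\chi_n(v_sx)$ is $1$-Lipschitz with values in $[0,1/2]$, so $\log(1-\chi_n)$ is $2$-Lipschitz along the flow $v_s$. Since $a_1v_s=v_{e^{-2}s}a_1$ and $(3+2)e^{-2}\le3$, the claim follows by induction.

Put $e_n=r_n\cdot\beta_1\eta_n$. The claim implies
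$$
e^{-3}We_n\le2\chi_nr_n\le e^3We_n.\tag{5.4}
$$
Since $\beta_1$ is self-adjoint, $\int e_n\,d\mu=\int h_n\,d\mu$. Now (5.3) and (5.4) give $\|H\|_1\le C\|f\|_1$.

Two comparisons remain. First, let $dg$ be Haar measure normalized by $\operatorname{vol}G_1=1$. The substitution $y=g'g$ gives
$$
\beta_1e_n(x)=\int_{G_1}\!\int_{G_1}r_n(gx)\eta_n(g'gx)\,dg'\,dg\le\int_{G_2}\eta_n(yx)\int_{G_1y}r_n(gx)\,dg\,dy\le C\beta_2h_n(x).
$$
Second, for $k\ge1$ the operator $\beta_1T^kW$ is given by a measure supported in $G_{k+2}$, whose density at $y$ is
$$
\int(1-|s|)_+\,1_{G_1}(a_{-k}v_{-s}y)\,ds.
$$
If $s$ and $s'$ both contribute, then $v_{e^{2k}(s'-s)}\in G_2$. The density is therefore at most $Ce^{-2k}$, and so $\beta_1T^kW\le C\beta_{k+2}$.

Combining these comparisons with (5.4) and (4.2), we get
$$
\beta_1T^k(\chi_jr_j)\le C\beta_{k+2}e_j\le C\beta_{k+3}\beta_1e_j\le C\beta_{k+3}\beta_2h_j\le C\beta_{k+5}h_j.
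$$
Substitution in (5.3) proves (5.2). □

THEOREM 5.5. *If $D\ge2$ is an integer and $0\le f\le e^D$, then*
$$
\int\min(1,\beta^*f)\,d\mu\le C\big(\|f\|_1\log D+\|f\|_1^{1/2}+D^{-1}\big).
$$

*Proof.* Take $\mathcal N$ from Lemma 4.9 and the $h_j$ from Lemma 5.1. By (4.6), it suffices to bound the integral of the supremum, over $n\in\mathcal N$, of the sum in (5.2). Let $n\in J_i$.

At most $16D^2$ nonzero terms have $j\ge2^{i-1}$. With $\delta=D^{-3}$, their sum is at most
$$
16D^{-1}+\sum_{j\ge0}(\beta^*h_j-\delta)_+.
$$
This function is independent of $n$. By (4.4) its integral is at most $16D^{-1}+C\|f\|_1\log D$.

For the other terms put $H_{l,i}=\sum_{l\le j<2^{i-1}}h_j$. Summation by parts gives
$$
\sum_{j<2^{i-1}}\beta_{n-j+5}h_j=\beta_{n+5}H_{0,i}+\sum_{1\le l<2^{i-1}}(\beta_{n-l+5}-\beta_{n-l+6})H_{l,i}.
$$
The first term is at most $\beta^*H$. Since $H\le2$, we have $\|\beta^*H\|_2\le C\|f\|_1^{1/2}$.

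Let $O_i$ be the maximum over $n\in J_i$ of the absolute value of the last sum. By (4.8), the Schwarz inequality and $H_{l,i}\le2$,
$$
\|O_i\|_2^2\le C\Big(2^{-i}\sum_l\|H_{l,i}\|_2\Big)^2\le C2^{-i}\sum_l\|H_{l,i}\|_1=C\sum_{j<2^{i-1}}\frac j{2^i}\|h_j\|_1.
$$
Summing over $i$, we obtain $\|\sup_iO_i\|_2^2\le C\|H\|_1\le C\|f\|_1$. □

*Proof of Theorem* 0.7, *first assertion.* We may assume $f\ge0$. Let $D_k=2^{2^k}$. Write $f=\sum_{k\ge0}f_k$, where $f_0$ is the part of $f$ on $\{f\le e^{D_0}\}$ and $f_k$ is the part on $\{e^{D_{k-1}}<f\le e^{D_k}\}$. The hypothesis gives $\sum2^k\|f_k\|_1<\infty$. Since $\|f_k\|_1^{1/2}\le2^k\|f_k\|_1+2^{-k}$, Theorem 5.5 implies
$$
\sum_k\int\min(1,\beta^*f_k)\,d\mu<\infty.
$$
Each $f_k$ is bounded, so $\sum_k\beta^*f_k<\infty$ a.e. We may therefore pass to the limit term by term in $\beta_tf=\sum_k\beta_tf_k$, using Lemma 4.3. □

## 6. Pointwise statements in the plane

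Let $\mu$ be an integrable measure on $\mathcal R_2$, and let $f(\nu)=\nu(B)$.

LEMMA 6.1. *The following statements hold for a.e. $\nu$. If $\limsup_{t\to\infty}\beta_tf(\nu)<\infty$, then $\nu$ is bounded. If $\nu$ is bounded, then $\beta_tf(\nu)-\nu_t(B)\to0$.*

*Proof.* We have $\beta_tf(\nu)=\nu_t(\psi^t)$, where
$$
\psi^t(x)=e^{2t}\beta_t\{g\mid e^t|gx|<1\}.
$$
This function is radial and nonincreasing, vanishes outside $B$, and has integral $\pi$. The set of $k\in K$ with $|a_\tau ky|<1$ has measure at most $e^{-\tau}/|y|$. Hence (4.1) gives $\psi^t(x)\le C/|x|$ for $t\ge1$.

Choose $\epsilon$ so that $\int_{\epsilon B}\psi^t\,dm\le\pi/2$ for all $t\ge1$. By monotonicity, $\psi^t\ge1/2$ on $\epsilon B$. This proves the first statement.

Now let $\nu$ be bounded and satisfy Corollary 2.4. By (0.2) we may also assume $\int_B|x|^{-1}d\nu<\infty$. By compactness, it suffices to consider sequences $t\to\infty$ along which $\nu_t\to am$ for some $a$. Along such a sequence, the $\nu_t$-measure of the open or closed ball of radius $r$ tends to $a\pi r^2$, uniformly for $r\le1$. Integrating over level sets, we get
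$$
(\nu_t-am)\big(\min(\psi^t,\Lambda)\big)\to0\qquad(\Lambda>0).
$$
The remainder $(\psi^t-\Lambda)_+$ is at most $C|x|^{-1}1_{\{|x|<C/\Lambda\}}$. Its integrals against $m$ and $\nu_t$ are $O_\nu(\Lambda^{-1}+e^{-t})$. Letting $\Lambda\to\infty$, we conclude that $\nu_t(\psi^t)\to a\pi=\lim\nu_t(B)$. □

*Proof of Theorem* 0.3, III–IV. Under (0.5), Theorem 0.7 gives $\beta_tf\to c\pi$ a.e. By Lemma 6.1, a.e. $\nu$ is bounded and satisfies $\nu_t(B)\to c\pi$. Corollary 2.4 now gives (0.4).

Next let $\mu$ be any Siegel measure. By Corollary 2.4 and continuity of $t\mapsto\nu_t$, for a.e. $\nu$ the limit set is a segment $\{am\mid c_*(\nu)\le a\le c^*(\nu)\}$. The measure $g\nu$ then has the same limit set. By ergodicity, $c_*$ and $c^*$ are constant a.e.

Fatou's lemma gives $c_*\le c$. Lemma 4.3, applied to truncations of $f$, gives $\liminf\beta_tf\ge c\pi$ a.e. Hence $c_*\ge c$ by Lemma 6.1. □

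## 7. Forms of discriminant five

Let $\Gamma=\mathrm{SL}(2,\mathbf Z)$. Let $\mathcal P$ be the set of primitive vectors in $\mathbf Z^2$, and put $\mathcal P_R=\mathcal P\cap RB$. Recall that $\operatorname{Card}\mathcal P_R\sim6R^2/\pi$.

Let $\mathcal Q$ be the set of integral binary quadratic forms of discriminant $5$. None of them vanishes at a point of $\mathcal P$. With $e_1=(1,0)$, define
$$
d(v,v')=\operatorname{Card}\{Q\in\mathcal Q\mid Q(v)>0>Q(v')\},\qquad\mathcal Q(v)=\{Q\in\mathcal Q\mid Q(v)>0>Q(e_1)\}.
$$
Put $d(v)=d(v,e_1)$ and $o(v,v')=\operatorname{Card}(\mathcal Q(v)\cap\mathcal Q(v'))$. The number $d(v,v')$ counts the pairs $\pm Q$ which separate $v$ from $v'$. It is therefore the cardinality of $\mathcal Q(v)\triangle\mathcal Q(v')$, and $d$ is a $\mathrm{GL}(2,\mathbf Z)$-invariant pseudometric. It is finite by the next lemma, and
$$
d(v,v')=d(v)+d(v')-2o(v,v').\tag{7.1}
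$$
The sets $\mathcal Q(v)$ and their relation to continued fractions occur in Zagier [18] and Bengoechea [2]. We prove what we need.

LEMMA 7.2. *For $R\ge2$:*

(a) *$d(v)\le C\log R$ for all $v\in\mathcal P_R$;*

(b) *$d(v)>\frac14\log R$ for all but $CR^{7/4}$ elements of $\mathcal P_R$;*

(c) *$\sum_{v,v'\in\mathcal P_R}o(v,v')^{3/2}\le CR^4$.*

*Proof.* The only forms with $Q(1,0)>0>Q(0,1)$ are $x^2\pm xy-y^2$. Thus $d(v,v')=2$ whenever $v,v'$ is a basis of $\mathbf Z^2$.

Since $d(-v)=d(v)$, we consider $v=(p,q)$ with $q\ge1$. Write $p/q=[a_0;a_1,\dots,a_\ell]$. Set $v_{-1}=e_1$, $v_0=(a_0,1)$ and $v_j=a_jv_{j-1}+v_{j-2}$, so that $v_\ell=v$. Consecutive vectors form a basis. Hence $d(v)\le2(\ell+1)\le C\log R$, which is (a).

For $0\le k\le\ell$ define $Q_k\in\mathcal Q$ by $Q_k(xv_k+yv_{k-1})=x^2+xy-y^2$. The recurrence, run forward and backward, shows that
$$
v_j=xv_k+yv_{k-1},\quad x\ge y\ge0\qquad(j\ge k),
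$$
$$
(-1)^{k-1-j}v_j=-xv_k+yv_{k-1},\quad y\ge x\ge0\qquad(j<k).
$$
So $Q_k(v_j)>0$ exactly when $j\ge k$. The $Q_k$ are thus distinct elements of $\mathcal Q(v)$, and $d(v)\ge\ell+1$.

Moreover $|v|\ge\frac13(1+|a_0|)a_1\cdots a_\ell$. The sum of $|v|^{-3/2}$ over the vectors with a given $\ell$ is therefore at most $C\zeta(3/2)^\ell\le Ce^\ell$. Summing over $\ell\le\frac14\log R$ and multiplying by $R^{3/2}$ gives (b).

For (c), let $Q(e_1)<0$, and let $\lambda_+>0>-\lambda_-$ be the eigenvalues of $Q$. Then $\lambda_-\ge1$ and $\lambda_+\lambda_-=5/4$. The set $\{Q>0\}$ is a double cone of angle $O(\lambda_+)$. If it contains $v\in\mathcal P_R$, then $1\le Q(v)\le\lambda_+R^2$. The directions of $\mathcal P_R$ are $R^{-2}$-separated. Hence
$$
\operatorname{Card}\{v\in\mathcal P_R\mid Q(v)>0\}\le CR^2/\lambda_-.
$$
A form with $\lambda_-\le H$ has coefficients $O(H)$. By fixing the middle coefficient and using the divisor bound, we see that there are $O(H^{5/4})$ such forms.

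Enumerate the forms with $Q(e_1)<0$ as $Q^1,Q^2,\dots$ in order of increasing $\lambda_-$. Then $Q^i$ is positive at no more than $Ci^{-4/5}R^2$ points of $\mathcal P_R$. A sum of $i^{1/2}$ over $o$ distinct positive integers is at least $\frac23o^{3/2}$. The sum in (c) is therefore at most $CR^4\sum_ii^{1/2-8/5}\le CR^4$. □

## 8. Delayed lattices

Let $n$ be a large integer and $L=n^6$. Constants in this section do not depend on $n$.

Choose real random variables $\eta_Q$, $Q\in\mathcal Q$, with $\eta_{-Q}=-\eta_Q$, independently for distinct pairs $\pm Q$. Give each the Cauchy distribution of scale $1/L$, so that $\mathbf Ee^{i\theta\eta_Q}=e^{-|\theta|/L}$. Let $\xi_0$ be independent of these and uniform on $[0,n)$. Define labels
$$
\xi(v)=\xi_0+\sum_{Q\in\mathcal Q(v)}\eta_Q\ \in\ \mathbf R/n\mathbf Z\qquad(v\in\mathcal P).
$$
Then $\xi(-v)=\xi(v)$, and
$$
\xi(v)-\xi(v')=\sum_{Q(v)>0>Q(v')}\eta_Q.
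$$
This is a Cauchy variable of scale $d(v,v')/L$, reduced modulo $n$. The joint law of the differences is $\Gamma$-invariant. Given the differences, each $\xi(v)$ is uniform. Hence the law of $\xi$ is $\Gamma$-invariant.

For $z\in\mathbf R/n\mathbf Z$ let $\|z\|$ be the distance to $0$, and put $\Lambda(z)=(1-\|z\|)_+$. We move each primitive vector outward by an amount which its label determines:
$$
\omega^n=\sum_{v\in\mathcal P}\int_0^n\Lambda(y-\xi(v))\,e^{2Ly}\,\delta_{e^{Ly}v}\,dy.\tag{8.1}
$$
The random measure $\omega^n$ is even and nonatomic, vanishes on $B$, and has a $\Gamma$-invariant law. The weights preserve the asymptotic density, but the delays allow vectors of many different lengths to arrive at the same radius.

PROPOSITION 8.2. *We have $M(\omega^n)\le Cn$, and almost surely $\omega^n(RB)/R^2\to6/\pi$. There are absolute constants $0<c_1<c_2$ such that*
$$
\lim_{n\to\infty}\mathbf P\{c_1\log n\le M(\omega^n)\le c_2\log n\}=1.
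$$

*Proof.* Put $U(t)=e^{-2Lt}\omega^n(e^{Lt}B)$. Writing $R=e^{Ls}$, we have
$$
U(t)=\int_0^n\Delta(t-y,y)\,dy=\int_{t-n}^t\Delta(s,t-s)\,ds,\qquad\Delta(s,y)=R^{-2}\sum_{v\in\mathcal P_R}\Lambda(y-\xi(v)).
$$
The function $\Delta$ vanishes for $s\le0$, is at most $C$, and is $C$-Lipschitz in $y$. Thus $U\le Cn$, and $U$ is $Cn$-Lipschitz. A bar will denote conditional expectation given $\xi_0$.

*The conditional mean.* Let $k_a$ be the convolution of $\Lambda$ with the Cauchy distribution of scale $a$. Then
$$
\bar\Delta(s,y)=R^{-2}\sum_{v\in\mathcal P_R}k_{d(v)/L}(y-\xi_0).
$$
For $a>0$ the Cauchy density modulo $n$ is a Poisson kernel. It decreases with $\|z\|$, and so it is at most $1/(2\|z\|)$. Hence $k_a(z)\le C/(1+\|z\|)$ for all $a\ge0$, and
$$
\sup_t\bar U(t)\le C\log n.\tag{8.3}
$$
Let $s\ge1$. By Lemma 7.2 (a) and (b), when $n$ is large at least $R^2$ elements of $\mathcal P_R$ satisfy $s/4\le d(v)/L\le Cs$. The Cauchy density on the line is $a/(\pi(a^2+z^2))$, so for these elements $k_{d(v)/L}(-s)\ge1/(Cs)$. Therefore
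$$
\bar U(\xi_0)\ge\int_1^{\xi_0}\bar\Delta(s,\xi_0-s)\,ds\ge C^{-1}\log n\qquad(\xi_0\ge\sqrt n).\tag{8.4}
$$
For fixed $n$, $k_a\to1/n$ uniformly as $a\to\infty$. By Lemma 7.2 (b), $\bar U(t)\to6/\pi$ as $t\to\infty$.

*The fluctuation.* Write $\Lambda(z)=\sum_j\lambda_je^{2\pi ijz/n}$, and put $\alpha_j=2\pi|j|/(nL)$. Since $|\Lambda|$ and $|\Lambda'|$ are at most $1$,
$$
\sum_j|\lambda_j|^2\le1,\qquad\sum_j|\lambda_j|^2\alpha_j\le1/L.
$$
Averaging over $\xi_0$ makes distinct frequencies orthogonal. Using (7.1), we find
$$
\mathbf E|\Delta(s,y)-\bar\Delta(s,y)|^2=\sum_{j\ne0}|\lambda_j|^2R^{-4}\sum_{v,v'\in\mathcal P_R}e^{-\alpha_jd(v,v')}\big(1-e^{-2\alpha_jo(v,v')}\big).\tag{8.5}
$$
By Lemma 7.2 (c), this is at most $C/L$ for every $s$.

For $s\ge1$, Lemma 7.2 (b) and (c) show that all but $CR^4(Ls)^{-3/2}$ pairs satisfy $d(v),d(v')\ge Ls/4$ and $o(v,v')\le Ls/8$. Such pairs have $d(v,v')\ge Ls/4$. Thus (8.5) is also at most
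$$
C\big(e^{-\pi s/(2n)}+(Ls)^{-3/2}\big).
$$
Use the first bound for $s\le n^2$ and the second for $s>n^2$. The integral of (8.5) over $s$ is then at most $Cn^{-4}$. By the Schwarz inequality,
$$
\mathbf E\int_{\mathbf R}|U-\bar U|^2\,dt\le n\int_0^n\!\int_{\mathbf R}\mathbf E|\Delta-\bar\Delta|^2\,ds\,dy\le Cn^{-2}.
$$
Since $U-\bar U$ is $Cn$-Lipschitz, it tends to zero almost surely as $t\to\infty$. If its absolute value exceeds $1$ somewhere, then $\int|U-\bar U|^2dt\ge1/(Cn)$. Hence
$$
\mathbf P\{\sup_t|U-\bar U|>1\}\le C/n.
$$
Together with (8.3) and (8.4), this proves the proposition. □

## 9. A Siegel measure without asymptotic growth

*Proof of Theorem* 0.6. Put $\Phi(r)=r\varphi(r)$. Starting from $\rho_1=1$, we choose $n_1,\rho_2,n_2,\dots$ in turn. Given $\rho_k$, take $n_k$ so large that
$$
\frac2{\log n_k}\le\frac{c_1}{2^{k+1}},\qquad\mathbf P\Big\{c_1\le\frac{M(\omega^{n_k})}{\log n_k}\le c_2\Big\}\ge1-2^{-k},\tag{9.1}
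$$
and
$$
\frac{\varphi\big(2^{k+2}\rho_k^2\exp(2n_k^7)\big)}{\log n_k}\le4^{-k}.\tag{9.2}
$$
Condition (9.2) can be met because $\varphi(r)=o(\log\log r)$. Then, using $6/\pi<2$, take $\rho_{k+1}\ge2\rho_k$ so large that
$$
\mathbf P\{\omega^{n_k}(RB)\le2R^2\text{ for all }R\ge\rho_{k+1}/\rho_k\}\ge1-2^{-k}.\tag{9.3}
$$
Take the $\omega^{n_k}$ to be independent, and define
$$
\omega_k(E)=\frac{\rho_k^2}{\log n_k}\,\omega^{n_k}(\rho_k^{-1}E),\qquad\omega=\sum_{k\ge1}\omega_k.
$$

*Growth.* Put $U_k(R)=\omega_k(RB)/R^2$. Each $U_k$ is bounded, vanishes for $R\le\rho_k$, and is eventually less than $2/\log n_k$. By (9.1), (9.3) and the Borel–Cantelli lemma, almost surely for all large $k$,
$$
c_1\le\sup_RU_k(R)\le c_2,\qquad U_k(R)\le\frac2{\log n_k}\quad(R\ge\rho_{k+1}).
$$
Any $R$ lies in at most one interval $(\rho_k,\rho_{k+1})$. It follows that almost surely
$$
M(\omega)<\infty,\qquad\limsup_{R\to\infty}\frac{\omega(RB)}{R^2}\ge c_1,\qquad\limsup_{k\to\infty}\frac{\omega(\rho_kB)}{\rho_k^2}\le\frac{c_1}2.\tag{9.4}
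$$

Given $\omega$, let $\Pi'$ be a Poisson process of intensity $\omega/2$, and identify $\Pi=\Pi'\cup(-\Pi')$ with its counting measure. Since $\omega$ is nonatomic, almost surely $\Pi'$ is simple and disjoint from $-\Pi'$. The strong law for the Poisson process gives $\Pi(RB)/\omega(RB)\to1$. Also $\Pi(B)=0$. Thus $\Pi$ satisfies (9.4) as well.

In particular $\Pi_t$ does not converge. Indeed, a limit $\eta$ would satisfy $\eta_s=\eta$ for all $s$. It would then give no mass to the unit circle, and $\Pi_t(B)$ would converge.

*Invariance.* Independently of everything above, let $g\in G$ be the image of a Haar distributed point of $G/\Gamma$ under a Borel section. Since the law of $\Pi$ is $\Gamma$-invariant, the law $\mu'$ of $\nu=g\Pi$ is $G$-invariant. Almost surely $M(\nu)<\infty$, and $\nu_t=g\Pi_t$ does not converge.

*The moment.* Put $X_k=(g\omega_k)(B)$ and $X=\sum_kX_k$. Siegel's formula [13] states that the mean of $\sum_{v\in\mathcal P}\psi(gv)$ over $G/\Gamma$ is $(6/\pi^2)\int\psi\,dm$. Since each label is uniform, (8.1) gives
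$$
\mathbf EX_k=\frac6{\pi\log n_k}.
$$
A unimodular lattice has at most two primitive vectors in $B$, so $X_k\le2\rho_k^2\exp(2n_k^7)$. For some $k$ we have $X\le2^kX_k$. Hence, by (9.2),
$$
\mathbf E\Phi(2X)\le\sum_k\mathbf E\Phi(2^{k+1}X_k)\le\sum_k2^{k+2}4^{-k}<\infty.
$$
Given $g$ and $\omega$, the variable $Y=\nu(B)$ has mean $X$ and variance $2X$. Since $\Phi(r)\le C_\varphi(r+r^2)$, separating the cases $Y\le2X$ and $Y>2X$ gives
$$
\Phi(Y)\le\Phi(2X)+C_\varphi\big(Y+4(Y-X)^2\big).
$$
Therefore $\mathbf E\Phi(Y)<\infty$.

Almost every ergodic component $\mu$ of $\mu'$ is now a Siegel measure with the required moment. It is carried by counting measures of symmetric discrete sets for which $\nu_t$ does not converge. These measures are nonzero, so $c(\mu)>0$. By Theorem 0.3, IV, we must have $c^*>c(\mu)$, and the lower and upper limits of $N_\nu(R)/R^2$ are $\pi c(\mu)$ and $\pi c^*$ a.e. □

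*Proof of Theorem* 0.7, *second assertion.* Take the measure $\mu$ just constructed and $f(\nu)=\nu(B)$. By Lemma 6.1, $\beta_tf(\nu)-\nu_t(B)\to0$ a.e. Hence $\beta_tf$ diverges a.e. □
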